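# Sharp heat kernel estimates on compact symmetric spaces and for all root systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to multiplicative constants, the heat kernel of every compact symmetric space, uniformly up to the cut locus. We do the same for the Weyl-invariant Dunkl and Heckman–Opdam heat kernels in both space variables, for the positive spherical functions uniformly in the spectral parameter, and for the full Dunkl kernel. The results hold for all root systems and all positive multiplicities, and settle conjectures of Graczyk and Sawyer, one of them in a necessarily corrected form. They rest on one theorem about weighted convex polyhedra. As an application we obtain optimal pointwise bounds for holomorphic Sobolev spaces.

## 1. Introduction

Thangavelu's description [T] of the Segal–Bargmann images of Sobolev spaces depends on two heat kernels: that of a compact symmetric space $X$, and that of its noncompact dual. For the dual he used the sharp estimate of Anker and Ostellari. For $X$ he had to pass to a compact group, which loses a polynomial factor. We address the underlying problem of finding the true size of these kernels.

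An estimate is called *sharp* if its upper and lower bounds differ only by a constant factor. In particular, the two Gaussian factors must agree. To my knowledge, the best previous results are the following.

* **Compact symmetric spaces.** Nowak, Sjögren and Szarek proved sharp estimates for spheres [NSS1] and then in rank one [NSS2].
* **Noncompact symmetric spaces and Heckman–Opdam theory.** Sharp estimates with one point at the origin are due to Anker–Ji [AJ], Anker–Ostellari [AO] and Schapira [S]. Graczyk and Sawyer proved a two-point estimate in complex type $A$ and conjectured a general one; see [GS3]. Plewa [P] recently corrected their formula and proved it in rank one.
* **Spherical functions.** Graczyk and Sawyer conjectured product estimates uniform in the spectral parameter. They proved them in type $A$ in the flat case [GS1], and in type $A$ and rank one in the curved case [GS2].
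* **The Dunkl kernel.** Beyond rank one, sharp estimates are known for $A_2$ [GS4] and for dihedral groups [AT]. For general groups, Dziubański and Hejna [DH] proved heat kernel bounds with different Gaussians on the two sides.

We remove all these restrictions on rank and type.

### Results

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Unless stated otherwise, constants depend only on the fixed space or weight.

Let $X$ be a simply connected compact symmetric space of dimension $n$ and rank $r$. Let $\Sigma^+$ be its positive restricted roots, with multiplicities $2k_\alpha$. Every pair of points is congruent to a pair $(o,\operatorname{Exp}H)$, where $0\le\alpha(H)\le\pi$ for all $\alpha\in\Sigma^+$. Their distance is $|H|$.

**Theorem 1.** *For all such $H$ and $0<t\le1$, the heat kernel of $X$ satisfies*
$$
\mathsf h_t(o,\operatorname{Exp}H)\asymp t^{-n/2}e^{-|H|^2/4t}\prod_{\alpha\in\Sigma^+}\bigl(t+\pi-\alpha(H)\bigr)^{-k_\alpha}.
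$$

For $t\ge1$ the kernel is comparable to $1$. Every compact symmetric space is covered by some $\mathbb R^d\times X$, so summing over deck transformations gives its sharp estimate too.

The general theorem involves no symmetry. Let $\Omega=\{\ell_j>0\text{ for all }j\}\subset\mathbb R^r$ be nonempty, where the $\ell_j$ are finitely many nonconstant affine functions. Put
$$m=e^f\prod_j\ell_j^{2k_j},\qquad k_j>0.$$
We consider two cases.

* In the *conic case*, the $\ell_j$ are linear, $f=0$, and $0<t<\infty$.
* In the *bounded case*, $\Omega$ is bounded, $f$ is smooth near $\overline\Omega$, and $0<t\le1$.

Let $p_t$ be the heat kernel of $L=\Delta+\nabla\log m\cdot\nabla$ with respect to $d\mu=m\,dz$, with reflecting boundary conditions (see §2).

**Theorem 2.** *In both cases, for all $x,y\in\Omega$,*
$$
p_t(x,y)\asymp t^{-r/2}e^{-|x-y|^2/4t}\prod_j\bigl(t+\ell_j(x)\ell_j(y)\bigr)^{-k_j}.
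$$

Now let $\Sigma$ be a root system spanning $\mathbb R^r$, with Weyl group $W$, open chamber $\mathfrak a^+$ and a $W$-invariant multiplicity $k>0$. Let $\Sigma_0^+$ be the set of indivisible positive roots. Put
$$\kappa_\alpha=k_\alpha+k_{2\alpha},\qquad \rho=\sum_{\alpha\in\Sigma^+}k_\alpha\alpha,\qquad G_t(z)=(4\pi t)^{-r/2}e^{-|z|^2/4t},$$
where $k_{2\alpha}=0$ if $2\alpha\notin\Sigma$. We use the normalization of symmetric spaces, so the root system in [S] is our $2\Sigma$. We assume $\Sigma$ is crystallographic, except in Theorems 3(a) and 5.

**Theorem 3.**

(a) *(Dunkl.) For $m=\prod_{\Sigma^+}\alpha^{2k_\alpha}$ on $\mathfrak a^+$ and all $t>0$,*
$$p_t(x,y)\asymp G_t(x-y)\prod_{\Sigma^+}(t+\alpha(x)\alpha(y))^{-k_\alpha}.$$

(b) *(Compact Heckman–Opdam.) For $m=\prod_{\Sigma^+}(\sin\alpha)^{2k_\alpha}$ on the alcove $\{0<\alpha<\pi\text{ for all }\alpha\in\Sigma^+\}$ and $0<t\le1$,*
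$$p_t(x,y)\asymp G_t(x-y)\prod_{\Sigma^+}\Bigl[\bigl(t+\alpha(x)\alpha(y)\bigr)\bigl(t+(\pi-\alpha(x))(\pi-\alpha(y))\bigr)\Bigr]^{-k_\alpha}.$$

(c) *(Noncompact Heckman–Opdam.) For $m=\prod_{\Sigma^+}(\sinh\alpha)^{2k_\alpha}$ on $\mathfrak a^+$ and all $t>0$,*
$$p_t(x,y)\asymp G_t(x-y)\,e^{-|\rho|^2t-\rho\cdot(x+y)}\prod_{\Sigma_0^+}\frac{A_\alpha\,(t+A_\alpha)^{\kappa_\alpha-1}}{(t+\alpha(x)\alpha(y))^{\kappa_\alpha}},$$
*where $A_\alpha=(1+\alpha(x))(1+\alpha(y))$.*

Part (a) is equivalent to the conjecture in [GS1]. Part (c) is the conjecture in [GS3] with $t+1+\alpha(x+y)$ replaced by $t+A_\alpha$. By [P], this correction is already necessary in rank one.

Let $\varphi_\lambda$ be the Heckman–Opdam hypergeometric function, so that $L\varphi_\lambda=(\lambda\cdot\lambda-|\rho|^2)\varphi_\lambda$ and $\varphi_\lambda(0)=1$. For geometric multiplicities these are Harish-Chandra's spherical functions.

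**Theorem 4.** *Uniformly in $\lambda,x\in\overline{\mathfrak a^+}$,*
$$
\varphi_\lambda(x)\asymp e^{(\lambda-\rho)\cdot x}\prod_{\Sigma_0^+}\frac{1+\alpha(x)}{(1+\alpha(\lambda)\alpha(x))^{\kappa_\alpha}}\left(\frac{1+\alpha(\lambda)(1+\alpha(x))}{1+\alpha(\lambda)}\right)^{\kappa_\alpha-1}.
$$

Next let $\Sigma$ be reduced, with Dunkl kernel $E_k$. For $x,y\in\overline{\mathfrak a^+}$ and $w\in W$ put
$$D_w=x\cdot(y-wy)\ge0,\qquad M_w=\max\prod_{i=0}^{q}(1+D_{w_i})^{-1}.$$
The maximum is over all chains $w=w_0,\dots,w_q=\mathrm{id}$ in which each $w_{i+1}w_i^{-1}$ is a reflection. Chains of reflections also appear in [DH].

**Theorem 5.** *For every finite reflection group,*
$$E_k(x,wy)\asymp e^{x\cdot y}\,M_w\prod_{\Sigma^+}(1+\alpha(x)\alpha(y))^{-k_\alpha}.$$

This also gives the sharp estimate of the full Dunkl heat kernel, which by [R] equals
$$c\,t^{-r/2-\sum_{\Sigma^+} k_\alpha}\,e^{-(|x|^2+|y|^2)/4t}E_k(x,y/2t).\tag{1}$$
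We do not treat the non-invariant Heckman–Opdam heat kernel. The application to the Segal–Bargmann transform is Theorem 11 in §9.

### Method

Both bounds in Theorem 2 follow the Euclidean Brownian bridge from $x$ to $y$.

For the upper bound we use exponential weights, as in Davies [D]. We choose the weight so that a harmonic oscillator centred on the bridge appears. This is related to the method of self-similar variables [EK].

For the lower bound we use Nash's logarithmic functional [N], taken against a Gaussian that moves with the bridge.

In logarithmic time, the weight looks homogeneous from the bridge except near boundedly many transitions. The errors in both arguments are therefore integrable, uniformly in $t,x,y$.

## 2. Preliminaries

For every weight $m$ above, let $\mathcal E(g)=\int_\Omega|\nabla g|^2d\mu$. Its domain is the closure, in the form norm on $L^2(\mu)$, of the compactly supported Lipschitz functions on $\overline\Omega$. This Dirichlet form defines $L$ and $P_t=e^{tL}$. The kernel $p_t$ is smooth in the interior.

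Since $m$ vanishes on $\partial\Omega$ and $\nabla m$ is locally integrable on $\overline\Omega$, integration by parts against $\mu$ produces no boundary terms. Put
$$B=\nabla\log m,\qquad \hat p_t(x,y)=\sqrt{m(x)m(y)}\,p_t(x,y),\qquad \theta(u)=\frac u{1+u}.$$
Theorem 2 is then the statement
$$\hat p_t(x,y)\asymp G_t(x-y)\prod_j\theta\bigl(\ell_j(x)\ell_j(y)/t\bigr)^{k_j}.\tag{2}$$

For $\gamma\in\Omega$ and $\tau>0$ write
$$Z=z-\gamma,\qquad\delta_j=\ell_j(\gamma)/\sqrt\tau,\qquad\varepsilon=\max_j\min(\delta_j,\delta_j^{-1}).$$
In the bounded case we require $\tau\le1$ and replace $\varepsilon$ by $\max(\varepsilon,\sqrt\tau)$. Thus $\varepsilon\le 1$ always.

Given $t,x,y$, we use these quantities along the bridge
$$\gamma(s)=\frac{(t-s)x+sy}t,\qquad\tau(s)=\frac{s(t-s)}t\asymp\min(s,t-s),\qquad 0<s<t.$$
Note that
$$\frac{z-x}s+\frac{z-y}{t-s}=\frac Z\tau.\tag{3}$$

**Lemma 6.** *For $a,b>0$ put*
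$$\delta(s)=\frac{(t-s)a+sb}{t\sqrt{\tau}},\qquad\vartheta(s)=\frac{(t-s)a}{(t-s)a+sb}.$$
*For fixed $c>0$, uniformly in $a,b,t$,*
$$\int_{\{\delta\le c\}}\frac{ds}{2\tau}=\int_{\{\delta\le c\}}\frac{\vartheta\,ds}\tau=-\log\theta(ab/t)+O(1),$$
*and $\int_0^t\min(\delta,\delta^{-1})^{1/2}\,ds/\tau\lesssim1$. Consequently $\int_0^t\varepsilon^{1/2}\,ds/\tau\lesssim1$.*

*Proof.* Substitute $e^{2\sigma}=sb/((t-s)a)$. Then
$$d\sigma=\frac{ds}{2\tau},\qquad\delta=2\sqrt{ab/t}\,\cosh\sigma,\qquad\vartheta(\sigma)+\vartheta(-\sigma)=1.$$
The assertions follow from symmetry and from $\cosh\sigma\asymp e^{|\sigma|}$. In the bounded case use also $\int_0^t\tau^{-3/4}ds\lesssim1$. ∎

## 3. The upper bound

Define
$$\mathcal T(g)=\mathcal E(g)+\int\frac{|Z|^2}{16\tau^2}g^2\,d\mu,\qquad\Lambda(\gamma,\tau)=\inf_{\|g\|_{L^2(\mu)}=1}\mathcal T(g).$$
The infimum may be taken over compactly supported Lipschitz functions. The next lemma holds for every weight in this paper.

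**Lemma 7.** *If $\Lambda(\gamma(s),\tau(s))\ge r/(4\tau(s))+e(s)$ with $e\in L^1(0,t)$, then*
$$\hat p_t(x,y)\le G_t(x-y)\exp\Bigl(-\int_0^te(s)\,ds\Bigr).$$

*Proof.* Put
$$\psi_s(z)=\frac{|z-x|^2}{8s}-\frac{|z-y|^2}{8(t-s)}.$$
By (3), $\partial_s\psi+|\nabla\psi|^2=-|Z|^2/(16\tau^2)$.

First impose a Dirichlet condition outside a large ball, so that $\psi_s$ is bounded and Lipschitz. A solution $u_s$ of the heat equation then satisfies
$$\frac12\frac d{ds}\|e^{\psi}u\|^2=-\mathcal E(e^\psi u)+\int(\partial_s\psi+|\nabla\psi|^2)e^{2\psi}u^2d\mu\le-\Lambda\|e^\psi u\|^2.$$
Integrate over $[\eta,t-\eta]$ and let the ball grow. The semigroups converge strongly, so for compactly supported $u,v$,
$$\langle P_{t-2\eta}u,v\rangle\le\Bigl(\frac\eta{t-\eta}\Bigr)^{r/2}e^{-\int_\eta^{t-\eta}e}\,\|e^{\psi_\eta}u\|\,\|e^{-\psi_{t-\eta}}v\|.$$

Take $u=\chi G_\eta(\cdot-x)/m$ and $v=\chi G_\eta(\cdot-y)/m$, where $\chi\in C_c(\Omega)$ equals $1$ near $x$ and $y$. As $\eta\to0$, the left side tends to $p_t(x,y)$. The product of the two norms is asymptotic to
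$$(4\pi\eta)^{-r/2}e^{-|x-y|^2/4t}\bigl(m(x)m(y)\bigr)^{-1/2}.$$
This proves the lemma. ∎

We shall use the localization identity, valid for Lipschitz functions with $\chi_1^2+\chi_2^2=1$:
$$\mathcal T(g)=\mathcal T(\chi_1g)+\mathcal T(\chi_2g)-\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)g^2d\mu.\tag{4}$$

**Lemma 8.** *For the weights of Theorem 2,*
$$4\tau\Lambda(\gamma,\tau)\ge r+\sum_{\delta_j\le1}2k_j-C\varepsilon^{1/2}.$$

*Proof.* Since $\Lambda\ge0$, we may assume that $\varepsilon$ is small. Let $I=\{j:\delta_j\le1\}$ and $n_I=r+\sum_I2k_j$. Then $\ell_j(\gamma)\le\varepsilon\sqrt\tau$ for $j\in I$, and $\ell_j(\gamma)\ge\sqrt\tau/\varepsilon$ otherwise.

The equations $\ell_j=0$, $j\in I$, have a common solution. This is clear in the conic case. In the bounded case, inconsistency would make a fixed linear combination of these $\ell_j$ equal to $1$, which is impossible for small $\varepsilon$. By linear algebra there is a solution $\tilde\gamma$ with $|\tilde\gamma-\gamma|\lesssim\varepsilon\sqrt\tau$. Put $\tilde Z=z-\tilde\gamma$.

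On the part of $\Omega$ where $|Z|\le2\sqrt{\tau/\varepsilon}$ we have $|\tilde Z|^2=|Z|^2+O(\varepsilon^{1/2}\tau)$ and
$$r+B\cdot\tilde Z=r+\sum_j2k_j\frac{\ell_j(z)-\ell_j(\tilde\gamma)}{\ell_j(z)}+\nabla f\cdot\tilde Z=n_I+O(\varepsilon^{1/2}).$$
For $g$ supported there, integration by parts gives
$$0\le\int\Bigl|\nabla g+\frac{\tilde Z}{4\tau}g\Bigr|^2d\mu=\mathcal E(g)+\int\Bigl(\frac{|\tilde Z|^2}{16\tau^2}-\frac{r+B\cdot\tilde Z}{4\tau}\Bigr)g^2d\mu.$$
Hence $4\tau\mathcal T(g)\ge(n_I-C\varepsilon^{1/2})\|g\|^2$.

For $g$ supported in $|Z|\ge\sqrt{\tau/\varepsilon}$, the potential alone gives $4\tau\mathcal T(g)\ge\|g\|^2/(4\varepsilon)\ge n_I\|g\|^2$. Combine the two regions using (4), with $|\nabla\chi_i|^2\lesssim\varepsilon/\tau$. ∎

Apply Lemma 7 with
$$e(s)=\sum_j\frac{k_j\mathbf 1_{\delta_j\le1}}{2\tau}-\frac{C\varepsilon^{1/2}}\tau.$$
By Lemma 6, this gives the upper bound in (2).

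## 4. The lower bound

Keep the weights of Theorem 2. Let $\nu$ be the probability measure on $\Omega$ proportional to $e^{-|Z|^2/4\tau}d\mu$. Write $\|\cdot\|_\nu$ for its $L^2$ norm, and put
$$\|h\|_*=\|h\|_\nu+\sqrt\tau\,\|\nabla h\|_\nu,\qquad q_j(z)=\frac{\ell_j(\gamma)}{\ell_j(z)}-\mathbf 1_{\delta_j>1}.$$

**Lemma 9.** *The following hold uniformly in $\gamma,\tau$.*

(i) *The density satisfies*
$$\frac{d\nu}{dz}\lesssim\tau^{-r/2}e^{-|Z|^2/4\tau}\prod_j\Bigl(\frac{\ell_j(z)}{\ell_j(\gamma)+\sqrt\tau}\Bigr)^{2k_j}.$$
*In particular, $\int|Z|^pd\nu\lesssim\tau^{p/2}$ for each fixed $p\ge0$.*

(ii) $\operatorname{Var}_\nu h\lesssim\tau\|\nabla h\|_\nu^2$.

(iii) $\int|hq_j|\,d\nu\lesssim\varepsilon\|h\|_*$.

*Here $h$ may be any sum of a polynomial and an element of the domain of $\mathcal E$.*

*Proof.* (i) Fix a closed ball $\mathfrak B\subset\Omega$. Consider the set $\gamma+\sqrt\tau\,\mathfrak B$ in the conic case, and $(1-\sqrt\tau/2)\gamma+(\sqrt\tau/2)\mathfrak B$ in the bounded case. On this set, $|Z|\lesssim\sqrt\tau$ and $\ell_j\gtrsim\ell_j(\gamma)+\sqrt\tau$. This bounds the normalizing integral from below. The moment bound follows because each quotient in the product is $\lesssim1+|Z|/\sqrt\tau$.

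By density, it suffices to prove (ii) and (iii) for compactly supported Lipschitz $h$.

(ii) Apart from the factor $e^f$, the density is a Gaussian of variance $2\tau$ times a log-concave function. The Brascamp–Lieb inequality [BL] gives Poincaré constant $2\tau$ for such a measure. Since $e^f\asymp1$, that factor only changes the constant.

(iii) Fix $z_0\in\Omega$. Let $\xi(z)=z_0$ in the conic case, and $\xi(z)=z_0-z$ in the bounded case. Then $\xi\cdot B\ge c\sum_j\ell_j^{-1}-C$, with $C=0$ in the conic case. Integrating the divergence of $|h|\,\xi\,d\nu/dz$ gives
$$\int\frac{|h|}{\ell_j}\,d\nu\lesssim\int\Bigl(|\nabla h|+\bigl(\tau^{-1/2}+|Z|/\tau\bigr)|h|\Bigr)d\nu.\tag{5}$$
The right side is $\lesssim\tau^{-1/2}\|h\|_*$. This proves (iii) when $\delta_j\le1$.

When $\delta_j>1$, use
$$|q_j|\lesssim\frac{|Z|}{\ell_j(z)}\lesssim\frac1{\ell_j(\gamma)}\Bigl(|Z|+\frac{|Z|^2}{\ell_j(z)}\Bigr)$$
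and apply (5) to $|Z|^2h$. By Cauchy–Schwarz and (i), we get $\int|hq_j|d\nu\lesssim\delta_j^{-1}\|h\|_*$. ∎

Write $\nu_s$ for the measure attached to $(\gamma(s),\tau(s))$. We include a potential for use in §6.

**Proposition 10.** *Let $V\ge0$ be bounded and locally Lipschitz, and let $p^V$ be the heat kernel of $L-V$. With a constant independent of $V$,*
$$\hat p^V_t(x,y)\gtrsim G_t(x-y)\prod_j\theta\bigl(\ell_j(x)\ell_j(y)/t\bigr)^{k_j}\exp\Bigl(-\int_0^t\!\!\int V\,d\nu_s\,ds\Bigr).$$

*Proof.* Fix $\beta>0$ and $0<\eta<t$. For $s\ge\eta$ define
$$u_s=\beta+e^{(s-\eta)(L-V)}\frac{G_\eta(\cdot-x)}{m(x)},\qquad\Gamma_s=\log G_s(\cdot-x),\qquad Y_s=\log u_s-\Gamma_s.$$
For $\eta\le s<t$ put $N(s)=\int Y_s\,d\nu_s$. The function $\log(u_s/\beta)$ is bounded and belongs to the form domain. As an $L^2(\mu)$-valued function of $s$, it is continuous for $s\ge\eta$ and differentiable for $s>\eta$. This justifies the following calculations.

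*Step 1: a differential inequality.* Test the equation for $u$ against $u^{-1}d\nu/d\mu$. This gives
$$\int\partial_s\log u\,d\nu\ge\int\Bigl(|\nabla\log u|^2+\frac Z{2\tau}\cdot\nabla\log u-V\Bigr)d\nu.$$
Since $\partial_s\Gamma=\Delta\Gamma+|\nabla\Gamma|^2$, integration by parts gives
$$\int\partial_s\Gamma\,d\nu=\int\Bigl(|\nabla\Gamma|^2+\frac Z{2\tau}\cdot\nabla\Gamma-B\cdot\nabla\Gamma\Bigr)d\nu.$$
Put
$$v=\frac{z-x}{2s}-\frac{z-y}{2(t-s)},\qquad S=\frac{|z-x|^2}{4s}+\frac{|z-y|^2}{4(t-s)}.$$
Subtracting and using (3), we obtain
$$\int\partial_sY\,d\nu\ge\int\Bigl(|\nabla Y|^2-v\cdot\nabla Y-\frac{B\cdot(z-x)}{2s}-V\Bigr)d\nu.$$

Because $d\nu_s$ is proportional to $e^{-S}d\mu$, we have $N'=\int\partial_sY\,d\nu-\operatorname{Cov}_\nu(Y,\partial_sS)$. Another integration by parts gives
$$-\int v\cdot\nabla Y\,d\nu=\operatorname{Cov}_\nu\bigl(Y,\operatorname{div}v+v\cdot B-v\cdot\nabla S\bigr).$$
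Now $\operatorname{div}v$ is constant in $z$, and $\partial_sS+v\cdot\nabla S=0$. Therefore
$$N'\ge\|\nabla Y\|_\nu^2+\operatorname{Cov}_\nu(Y,v\cdot B)-\int\Bigl(\frac{B\cdot(z-x)}{2s}+V\Bigr)d\nu.\tag{6}$$

*Step 2: the drift terms.* Let $\vartheta_j$ be the function in Lemma 6 for $a=\ell_j(x)$, $b=\ell_j(y)$. Then
$$\frac{\ell_j(x)}s=\frac{\vartheta_j\ell_j(\gamma)}\tau,\qquad\frac{\ell_j(y)}{t-s}=\frac{(1-\vartheta_j)\ell_j(\gamma)}\tau,\qquad\frac d{ds}\log\ell_j(\gamma)=\frac1s-\frac{\vartheta_j}\tau.$$
Since the $\ell_j$ are affine, it follows that
$$v\cdot B=c(s)+\frac1\tau\sum_jk_j(1-2\vartheta_j)q_j+R_1,$$
$$\frac{B\cdot(z-x)}{2s}=\frac12\frac d{ds}\log m(\gamma)+\frac1\tau\sum_jk_j\vartheta_j(\mathbf 1_{\delta_j\le1}-q_j)+R_2.$$
Here $c(s)$ is independent of $z$. The remainders come from $f$ and vanish in the conic case.

In the bounded case, $|R_i|\lesssim|Z|/\tau$. Indeed, $\nabla f$ is bounded and Lipschitz, $|\gamma'|\lesssim1/\tau$, and
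$$v=\gamma'+O(|Z|/\tau),\qquad (z-x)/s=\gamma'+Z/s.$$
Thus $\|R_i\|_\nu\lesssim\varepsilon/\tau$ in both cases.

Apply Lemma 9 to $h=Y-N$. It gives
$$|\operatorname{Cov}_\nu(Y,v\cdot B)|\le C\varepsilon\tau^{-1/2}\|\nabla Y\|_\nu\le\|\nabla Y\|_\nu^2+C'\varepsilon^2/\tau.$$
Using also Lemma 9(iii) with $h=1$, we deduce from (6) that
$$N'\ge-\frac12\frac d{ds}\log m(\gamma)-\sum_j\frac{k_j\vartheta_j\mathbf 1_{\delta_j\le1}}\tau-\frac{C\varepsilon}\tau-\int V\,d\nu.$$

*Step 3: integration.* We have $N(\eta)\ge-\log m(x)$. By Lemma 9(i), $N(s)\to\log(u_t(y)/G_t(y-x))$ as $s\to t$. Lemma 6 now yields
$$u_t(y)\gtrsim\frac{G_t(x-y)\sqrt{m(\gamma(\eta))}}{m(x)\sqrt{m(y)}}\prod_j\theta\bigl(\ell_j(x)\ell_j(y)/t\bigr)^{k_j}\exp\Bigl(-\int_0^t\!\!\int V\,d\nu_s\,ds\Bigr).$$
Let $\beta\to0$ and then $\eta\to0$. The left side tends to $p_t^V(x,y)$, by interior continuity, the inequality $p^V\le p$, and the upper bound of §3. ∎

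Taking $V=0$ completes the proof of Theorem 2.

## 5. Proofs of Theorems 3(a), 3(b) and 1

We first check that the kernels in Theorem 3 are the usual invariant heat kernels [R, RR, S], up to normalization of the measure. Each usual semigroup preserves a dense space of smooth invariant functions on which its generator is $L$. This is the appropriate Schwartz space, or the space of trigonometric polynomials. Such an invariant space is a core. Integration by parts puts it in the domain of our generator, so the two self-adjoint generators coincide. In particular, the kernels extend continuously to the walls.

Part (a) is the conic case of Theorem 2.

Part (b) is the bounded case, with the affine functions $\alpha$ and $\pi-\alpha$. Indeed, $\sin u/(u(\pi-u))$ is smooth and positive near $[0,\pi]$.

Finally, let $X=U/K$ be simply connected. The closed alcove parametrizes the $K$-orbits. The radial measure is a constant multiple of the weight in (b), and the radial Laplacian is $L$ [H]. Finite sums of spherical functions form a core, so
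$$p_t(x,y)=c\int_K\mathsf h_t(\operatorname{Exp}x,g\operatorname{Exp}y)\,dg.$$
Set $x=0$ in (b) and use $n=r+2\sum_{\Sigma^+}k_\alpha$. This proves Theorem 1. ∎

## 6. Proof of Theorem 3(c)

Now $\Omega=\mathfrak a^+$ and $m=\prod(\sinh\alpha)^{2k_\alpha}$. We use two known facts.

First, by [S, Theorem 3.1],
$$\varphi_0(z)\asymp e^{-\rho\cdot z}\prod_{\Sigma_0^+}(1+\alpha(z)).\tag{7}$$
Second, by [HS, Part I, §2.1], on $\Omega$ we have
$$m^{1/2}(L+|\rho|^2)m^{-1/2}=\Delta-V_0,\qquad V_0=\sum_{\Sigma^+}\frac{k_\alpha(k_\alpha+2k_{2\alpha}-1)|\alpha|^2}{\sinh^2\alpha}.\tag{8}$$

Put $\tilde p_t=e^{|\rho|^2t}\hat p_t$. Since $m\asymp e^{2\rho\cdot z}\prod_{\Sigma_0^+}\theta(\alpha)^{2\kappa_\alpha}$, the claim is equivalent to
$$\tilde p_t(x,y)\asymp G_t(x-y)\prod_{\Sigma_0^+}\theta\bigl(\alpha(x)\alpha(y)/t\bigr)^{\kappa_\alpha}\,\theta(A_\alpha/t)^{1-\kappa_\alpha}.\tag{9}$$

We compare with two conic weights. At small scales we use $m_\kappa=\prod_{\Sigma_0^+}\alpha^{2\kappa_\alpha}$. At large scales we use $\varpi^2$, where $\varpi=\prod_{\Sigma_0^+}\alpha$. Denote their ground energies by $\Lambda_\kappa$ and $\Lambda_1$.

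The polynomial $\varpi$ is harmonic, so $\int|\nabla g|^2\varpi^2dz=\int|\nabla(\varpi g)|^2dz$. Multiplication by $\varpi$ therefore identifies the operator for the weight $\varpi^2$ with the Dirichlet Laplacian of $\Omega$.

### Small scales

Write $m=ce^{2f_0}m_\kappa$, where $f_0=\sum_{\Sigma^+} k_\alpha\log(\sinh\alpha/\alpha)$. Multiplication by $\sqrt c\,e^{f_0}$ turns $\mathcal E$ into the form for $m_\kappa$ plus the potential
$$\Delta f_0+|\nabla f_0|^2+\nabla\log m_\kappa\cdot\nabla f_0.$$
This potential is bounded. Indeed, $f_0$ has bounded first and second derivatives, and $W$-invariance makes $\partial_\alpha f_0$ vanish on $\{\alpha=0\}$.

By Trotter's formula and Theorem 2, (9) holds for $t\le3$. We also obtain
$$\Lambda-|\rho|^2\ge\Lambda_\kappa-C.\tag{10}$$

### A Hardy inequality

Let $d(z)$ be the minimum of the simple roots at $z$, and let $\mathcal Q(g)=\mathcal E(g)-|\rho|^2\|g\|^2$. We claim that
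$$\int\frac{g^2}{(1+d)^2}\,d\mu\lesssim\mathcal Q(g).\tag{11}$$

For $h=g/\varphi_0$ we have $\mathcal Q(g)=\int|\nabla h|^2\varphi_0^2\,d\mu$. By (7),
$$\varphi_0^2m\asymp\omega:=\prod_{\Sigma_0^+}\omega_\alpha(\alpha(z)),$$
where $\omega_\alpha(u)=u^{2\kappa_\alpha}$ for $u\le1$, and $\omega_\alpha(u)=u^2$ for $u\ge1$.

Let $\xi$ be the vector on which every simple root equals $1$. The rays $z_0+s\xi$, with $z_0\in\partial\Omega$, foliate $\Omega$, and $d=s$ on each ray. Along a ray, one factor of $\omega$ is $\omega_\alpha(s)$ and all the others increase. Hence
$$\int_0^s\frac{\omega(\sigma)}{(1+\sigma)^2}\,d\sigma\lesssim\frac{\omega(s)}{1+s}.$$
Integration by parts gives $\int h^2\omega(1+s)^{-2}ds\lesssim\int|hh'|\,\omega(1+s)^{-1}ds$. Cauchy–Schwarz and integration over the rays prove (11).

### The upper bound

Put $C_0=(r+2|\Sigma_0^+|)/4$. We show that for $\tau>2$,
$$\Lambda-|\rho|^2\ge\min(\Lambda_1,C_0/\tau)-\frac C{\tau\log^2\tau}.\tag{12}$$

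Let $\mathcal T'(g)=\mathcal T(g)-|\rho|^2\|g\|^2$, which is nonnegative. It suffices to consider $g$ with $\|g\|=1$ and $\mathcal T'(g)\le C_0/\tau$.

Put $R=\tau^{1/8}$. Let $\zeta$ be $\log d/\log R-1$, truncated to $[0,1]$, and set $\chi_1=\sin(\pi\zeta/2)$, $\chi_2=\cos(\pi\zeta/2)$. By (11),
$$\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)g^2d\mu\lesssim\frac1{\tau\log^2\tau},\qquad\|\chi_2g\|^2\lesssim\frac{R^4}\tau=\tau^{-1/2}.$$
The function $\chi_1g$ is supported in $\{d\ge R\}$, where $|V_0|\lesssim e^{-2R}$. So (8) gives
$$\mathcal T'(\chi_1g)\ge(\Lambda_1-Ce^{-2R})\|\chi_1g\|^2.$$
Now (4) and $\mathcal T'(\chi_2g)\ge0$ prove (12).

Use (10) for $\tau\le2$ and (12) for $\tau>2$. By Lemmas 6 and 8, we may apply Lemma 7 with
$$e(s)=|\rho|^2+\frac1{2\tau}\sum_{\Sigma_0^+}\bigl(\kappa_\alpha+(1-\kappa_\alpha)\mathbf 1_{\tau>2}\bigr)\mathbf 1_{\delta_\alpha\le1}-e_0(s),\qquad\int_0^t|e_0|\lesssim1.$$

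The function $\delta'_\alpha=\delta_\alpha+\tau^{-1/2}$ is the function $\delta$ of Lemma 6 for $a=1+\alpha(x)$, $b=1+\alpha(y)$. Moreover,
$$\{\delta_\alpha'\le\tfrac12\}\subset\{\delta_\alpha\le1,\ \tau>2\}\subset\{\delta'_\alpha\le2\}.$$
Thus the middle set has $ds/(2\tau)$-measure $-\log\theta(A_\alpha/t)+O(1)$. This proves the upper bound in (9).

### The lower bound

Suppose first that $d(x),d(y)\ge1$. Choose $V_*=C\sum_{\Sigma_0^+}\sinh^{-2}\alpha\ge|V_0|$, and let $\nu_s$ be the measures for the weight $\varpi^2$. Since $\alpha(\gamma)\ge1$, Lemma 9(i) gives, for each $\alpha\in\Sigma_0^+$,
$$\frac{d\nu_s}{dz}\lesssim\frac{\alpha(z)^2}{1+\tau}\,\tau^{-r/2}e^{-|Z|^2/5\tau}.$$
The function $u^2/\sinh^2u$ is bounded and integrable. Hence $\int V_*d\nu_s\lesssim(1+\tau)^{-3/2}$, whose integral over $(0,t)$ is bounded.

Apply Proposition 10 to $\min(V_*,j)$ and let $j\to\infty$. The resulting lower bound holds for the Feynman–Kac kernel of $\Delta-V_*$, killed at $\partial\Omega$. That kernel is at most $\tilde p_t$, by (8) and domain monotonicity along an exhaustion of $\Omega$ by relatively compact domains. Therefore
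$$\tilde p_t(x,y)\gtrsim G_t(x-y)\prod_{\Sigma_0^+}\theta\bigl(\alpha(x)\alpha(y)/t\bigr)\qquad\text{if }d(x),d(y)\ge1.\tag{13}$$

Now let $x,y$ be arbitrary and $t\ge3$. Fix a ball $\mathfrak B\subset\{d\ge1\}$. In the identity
$$\tilde p_t(x,y)=\iint\tilde p_1(x,x')\,\tilde p_{t-2}(x',y')\,\tilde p_1(y',y)\,dx'dy',$$
keep only $x'\in\gamma(1)+\mathfrak B$ and $y'\in\gamma(t-1)+\mathfrak B$. Use (9) for the outer factors and (13) for the middle one. The product of the three Gaussians is comparable to $G_t(x-y)$, because the terms linear in the two displacements cancel.

Fix a root $\alpha$, and let $a,b,a',b'$ be its values at $x,y,x',y'$. Then $a'\gtrsim1+a+b/t$ and $b'\gtrsim1+b+a/t$. So this root contributes at least a constant times
$$\theta(aa')^{\kappa_\alpha}\,\theta(bb')^{\kappa_\alpha}\,\theta(A_\alpha/t).$$
It remains to check that
$$\theta(aa')\,\theta(bb')\,\theta(A_\alpha/t)\gtrsim\theta(ab/t).$$
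By symmetry, assume $a\le b$.

* If $a\ge1$, the first two factors are comparable to $1$, and $A_\alpha\ge ab$.
* If $b\ge t$, the last two factors are comparable to $1$, and $aa'\gtrsim ab/t$.
* If $a<1$ and $b<t$, the product is $\gtrsim a\,\theta(b)(1+b)/t=ab/t$.

This proves (9). ∎

## 7. Proof of Theorem 4

By [S, §3.1], $\varphi_\lambda>0$ for real $\lambda$, and $|\varphi_\lambda|\le\varphi_{\operatorname{Re}\lambda}$ in general. Moreover, $\varphi_\lambda(z)\le e^{\lambda\cdot z}\varphi_0(z)$ for $\lambda,z\in\overline{\mathfrak a^+}$.

The identity
$$\int p_t(x,z)\varphi_\lambda(z)\,d\mu(z)=e^{t(\lambda\cdot\lambda-|\rho|^2)}\varphi_\lambda(x)$$
holds for imaginary $\lambda$ by the spectral definition of $p_t$. The bounds just quoted and Theorem 3(c) extend it analytically to all $\lambda$.

Fix $\lambda,x\in\overline{\mathfrak a^+}$. Then
$$d\sigma_t=e^{-t(|\lambda|^2-|\rho|^2)}p_t(0,z)\varphi_\lambda(z)\,d\mu(z)$$
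is a probability measure, and
$$\varphi_\lambda(x)=\int\frac{p_t(x,z)}{p_t(0,z)}\,d\sigma_t(z).$$
By Theorem 3(c), with constants independent of all variables, the integrand is comparable to
$$e^{-\rho\cdot x+x\cdot z/2t-|x|^2/4t}\prod_{\Sigma_0^+}\frac{1+\alpha(x)}{(1+\alpha(x)\alpha(z)/t)^{\kappa_\alpha}}\Bigl(\frac{t+(1+\alpha(x))(1+\alpha(z))}{t+1+\alpha(z)}\Bigr)^{\kappa_\alpha-1}.\tag{14}$$

This expression is at most $C_xe^{|x||z|/2t}$. For $t\ge1$, Theorem 3(c) and (7) give
$$\frac{d\sigma_t}{dz}\lesssim(t+|z|)^Ce^{-|z-2t\lambda|^2/4t}.$$
Hence the contribution of the region $|z-2t\lambda|>t^{3/4}$ tends to $0$ as $t\to\infty$.

On the complementary region, $z/t\to2\lambda$ uniformly. There (14) converges uniformly to the expression in Theorem 4, with $2\alpha(\lambda)$ in place of $\alpha(\lambda)$ in the product. This replacement changes the product only by a bounded factor. ∎

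## 8. Proof of Theorem 5

Put $K=\sum_{\Sigma^+}k_\alpha$ and $N=|\Sigma^+|$, and let $s_\alpha$ denote the reflection in $\alpha$. Define
$$U_w(s)=e^{-s\,x\cdot y}E_k(sx,wy),\qquad\Pi(s)=\prod_{\Sigma^+}(1+s\alpha(x)\alpha(y))^{-k_\alpha}.$$
The $U_w$ are positive [R]. Averaging (1) over $W$ and using Theorem 3(a), we get
$$\sum_wU_w(s)\asymp\Pi(s).\tag{15}$$
The defining differential-difference equation of $E_k$, taken in the radial direction, reads
$$\bigl(s^Ke^{sD_w}U_w\bigr)'=s^{K-1}e^{sD_w}\sum_{\Sigma^+}k_\alpha U_{s_\alpha w}.\tag{16}$$

If $s_\alpha w$ is shorter than $w$, then $\alpha(wy)\le0$, and so $D_{s_\alpha w}\le D_w$. Thus every $w$ is joined to the identity by a chain of at most $N$ steps along which $D$ does not increase. Consequently
$$(1+D_w)^{-N}\le M_w\le(1+D_w)^{-1},\qquad (1+D_w)^{-1}M_{s_\alpha w}\le M_w.\tag{17}$$

Let $S_j(w)$ and $I_j(w)$ be the supremum and infimum of $U_w/\Pi(1)$ on $[2^{-j},1]$. Only boundedly many $j$ will occur, so constants may depend on $j$. By (15), $S_j(w)\lesssim1$.

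Integrate (16) from $s/2$ to $s$, and use $e^{-cD_w}\lesssim M_w$. This gives
$$S_j(w)\lesssim M_w+\frac{\max_\alpha S_{j+1}(s_\alpha w)}{1+D_w},\qquad I_j(w)\gtrsim\frac{\max_\alpha I_{j+1}(s_\alpha w)}{1+D_w}.\tag{18}$$

*Upper bound.* Iterate the first inequality $q=N|W|$ times. By (17),
$$S_0(w)\lesssim M_w+\max\prod_{i<q}(1+D_{w_i})^{-1},$$
where the maximum is over walks by reflections starting at $w$. In each such walk some element $w'$ occurs at least $N$ times. These occurrences contribute at most $(1+D_{w'})^{-N}\le M_{w'}$. Together with the factors before the first occurrence, they give at most $M_w$. Hence $S_0(w)\lesssim M_w$.

*Lower bound.* Now put $q=|W|+N$. By (15), some $w_*$ satisfies $U_{w_*}(2^{-q})\gtrsim\Pi(2^{-q})$. The upper bound, applied to $(2^{-q}x,y)$, forces $D_{w_*}\lesssim1$. Since the right side of (16) is positive, it follows that $I_q(w_*)\gtrsim1$.

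Go from $w$ to the identity along an optimal chain without repetitions. Then go to $w_*$ in at most $N$ steps with $D\le D_{w_*}$. Iterating the second inequality of (18) along this walk gives $I_0(w)\gtrsim M_w$. ∎

## 9. The Segal–Bargmann transform

Let $X=U/K$ be of compact type and of dimension $n$. Write points of its complexification as $z=u\exp(iH)\cdot o$, with $u\in U$ and $H\in\overline{\mathfrak a^+}$. Let $dz$ now denote the invariant measure on $X_{\mathbb C}$, and let $C_tf$ be the holomorphic extension of $e^{t\Delta_X}f$. Put
$$\|f\|_s=\|(1-\Delta_X)^{s/2}f\|_2,\qquad J(H)=\prod_{\Sigma^+}\Bigl(\frac{\sinh2\alpha(H)}{2\alpha(H)}\Bigr)^{k_\alpha}.$$

**Theorem 11.** *Let $s\in\mathbb R$ and $t>0$. A holomorphic function $F$ on $X_{\mathbb C}$ has the form $C_tf$ with $\|f\|_s<\infty$ if and only if the integral below is finite. In that case*
$$\|f\|_s^2\asymp t^{-n/2}\int_{X_{\mathbb C}}|F(z)|^2(1+|H|^2)^sJ(H)^{-1}e^{-|H|^2/2t}\,dz.$$
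*Moreover,*
$$\sup_{\|f\|_s\le1}|C_tf(z)|^2\asymp t^{-n/2}(1+|H|^2)^{-s}J(H)^{-1}e^{|H|^2/2t}.$$
*The constants may depend on $s$ and $t$. For $s=0$ they are uniform in $0<t\le1$.*

The weight is explicit and positive for every real $s$. The pointwise bound is optimal, and improves [T, Theorem 4.1] by the factor $\prod_{\Sigma^+}(1+\alpha(H))^{k_\alpha}$. The uniform statement extends Hall's phase space bound for compact groups [Ha] to symmetric spaces.

*Proof.* We use the following standard facts, recalled in [T, §2]. The space $L^2(X)$ is a sum of irreducible subspaces indexed by $\lambda\in\rho+P^+$, where $P^+$ is the set of dominant points of a lattice. On the subspace indexed by $\lambda$, the operator $-\Delta_X$ acts by $|\lambda|^2-|\rho|^2$. If $F_\lambda$ are the components of $F|_X$, then Lassalle's Gutzmer formula says
$$\int_U|F(u\exp(iH)\cdot o)|^2du=\sum_\lambda\|F_\lambda\|_2^2\,\varphi_\lambda(2H).$$
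On the same subspace, evaluation at $z$ has squared norm $d_\lambda\varphi_\lambda(2H)$, where $d_\lambda$ is the dimension. Finally, $dz=cJ(H)^2\prod\alpha(H)^{2k_\alpha}\,dH\,du$.

Weyl's dimension formula gives $d_\lambda\asymp\prod_{\Sigma^+}\alpha(\lambda)^{2k_\alpha}$. Since $\alpha(\lambda)\ge\alpha(\rho)>0$, Theorem 4 gives
$$\varphi_\lambda(2H)\asymp J(H)^{-1}e^{2\lambda\cdot H}\prod_{\Sigma^+}(1+\alpha(\lambda)\alpha(H))^{-k_\alpha}.$$

Put $\xi=(H-2t\lambda)/\sqrt t$, and
$$a_\alpha=\frac{\alpha(H)^2/t}{1+\alpha(\lambda)\alpha(H)},\qquad b_\alpha=\frac{t\,\alpha(\lambda)^2}{1+\alpha(\lambda)\alpha(H)}.$$
Define $f_\lambda=e^{t(|\lambda|^2-|\rho|^2)}F_\lambda$. The integral expression in the theorem is then comparable to
$$\sum_\lambda\|f_\lambda\|_2^2\;t^{-r/2}\int_{\mathfrak a^+}e^{-|\xi|^2/2}(1+|H|^2)^s\prod_{\Sigma^+} a_\alpha^{k_\alpha}\,dH.\tag{19}$$
The supremum in the theorem is comparable to
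$$t^{-n/2}J(H)^{-1}e^{|H|^2/2t}\;t^{r/2}\sum_\lambda e^{-|\xi|^2/2}(1+|\lambda|^2)^{-s}\prod_{\Sigma^+} b_\alpha^{k_\alpha}.\tag{20}$$

For $p,q\ge0$ we have $p^2/(1+pq)\lesssim1+|p-q|^2$. Hence $a_\alpha,b_\alpha\lesssim1+|\xi|^2$. For fixed $t$, the ratio $(1+|H|^2)/(1+|\lambda|^2)$ and its reciprocal are also $\lesssim1+|\xi|^2$; this is not needed when $s=0$. Gaussian integration and summation now give the upper bounds for (19) and (20).

For the lower bounds, fix a large ball $\mathfrak B$ deep in $\mathfrak a^+$. One choice works for all $t\le1$.

In (19), restrict to $\xi\in\mathfrak B$, where $a_\alpha\gtrsim1$. Thus (19) is comparable to $\sum_\lambda(1+|\lambda|^2)^s\|f_\lambda\|_2^2$, which proves the first assertion.

In (20), restrict to $-\xi\in\mathfrak B$. There $b_\alpha\gtrsim1$, and there are $\gtrsim t^{-r/2}$ admissible $\lambda$. This proves the second assertion. ∎
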